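\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\PSL{\textnormal{PSL}}
\def\Mod{\textnormal{Mod}}
\def\Aut{\textnormal{Aut}}
\def\Sym{\textnormal{Sym}}
\def\Ax{\textnormal{Ax}}
\def\dist{\textnormal{dist}}

\begin{document}

\title{Deciding incompressibility of surfaces in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calegari \cite{Calegari} used stable commutator length to certify that certain non-injective maps of surface groups kill no simple loop. We give a certificate which works for {\em every} incompressible surface in {\em every} hyperbolic group. It follows that incompressibility is decidable in polynomial space, and we construct a hyperbolic group for which the problem is PSPACE-complete. The same method computes the lengths of all simple loops on an incompressible surface up to a bounded factor, and shows that the normalizer of a closed surface subgroup of a hyperbolic group is hyperbolic.
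\end{abstract}

\maketitle

In this note we show how to decide whether a homomorphism from a closed surface group to a hyperbolic group kills an essential simple loop. The simple loop conjecture predicts that for two-sided surfaces in $3$-manifolds this happens whenever the map is not injective. For other targets the prediction fails, as Cooper--Manning \cite{Cooper_Manning} and Louder \cite{Louder} showed in answer to a question of Minsky \cite{Minsky_question}, and one must somehow rule out infinitely many loops at once. Calegari \cite{Calegari} did this for surfaces which nearly realize the Gromov--Thurston norm of their homology class. That is a sufficient condition only; for instance it never applies to a null-homologous surface. For arbitrary targets the question is undecidable, by Irmer \cite{Irmer}. We give a necessary and sufficient certificate for hyperbolic targets.

Throughout, $G$ is a nonelementary hyperbolic group with a fixed finite generating set, $S$ is a closed oriented surface of genus $g\ge 2$ with basepoint $v$, and $\rho$ is a homomorphism from $\pi:=\pi_1(S,v)$ to $G$. We call $\rho$ {\em compressible} if it takes some essential simple loop to an element of finite order. When $G$ is torsion-free this is the usual notion.

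We specify $\rho$ by a {\em diagram}: a one-vertex triangulation of $S$ whose oriented edges are labelled by elements of $G$, with trivial product around each triangle. The {\em width} of a diagram is the greatest word length of a label. A {\em move} either flips an edge, or conjugates every label by the same generator of $G$ or its inverse. A diagram is {\em $N$-compressible} if some essential simple loop meeting the $1$-skeleton in at most $N$ points has image of finite order.

\begin{theorem}[Certificate]\label{certificate}
There is a constant $C_G$ with the following property. Let $\rho$ be given by a diagram of width at most $L$, and put $N=C_G(L+g)^4$. Then $\rho$ is compressible if and only if an $N$-compressible diagram can be reached by moves through diagrams of width at most $N$.

Consequently, for each $G$, incompressibility is decidable in space polynomial in $L$ and $g$. There is a torsion-free hyperbolic group for which this problem is PSPACE-complete.
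\end{theorem}

So the certificate is the finite list of diagrams that can be reached. The last assertion shows that, unless NP${}={}$PSPACE, no certificate which can be checked in polynomial time could do the same job.

Let $\Gamma_\rho\subset\Mod(S)$ be the stabilizer of the conjugacy class of $\rho$. Write $\tau$ for stable translation length in $G$, and $\ell$ for geodesic length in a fixed hyperbolic metric on $S$.

\begin{theorem}[Simple loops]\label{lengths}
If $\rho$ is incompressible then $\Gamma_\rho$ is finitely generated, and there is a constant $K$ so that every essential simple loop $\gamma$ satisfies
$$K^{-1}\min_{\phi\in\Gamma_\rho}\ell(\phi\gamma)\;\le\;\tau(\rho(\gamma))\;\le\; K\min_{\phi\in\Gamma_\rho}\ell(\phi\gamma).$$
\end{theorem}

Thus there are just three possibilities: $\rho$ compresses, or it has infinite stabilizer (like the fiber of a hyperbolic $3$-manifold), or it preserves the lengths of all simple loops up to a bounded factor. For injective maps we can say more.

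\begin{theorem}[Normalizers]\label{normalizers}
If $\rho$ is injective, then $\Gamma_\rho$ is convex cocompact in the sense of Farb--Mosher \cite{Farb_Mosher}, and the normalizer of $\rho(\pi)$ in $G$ is hyperbolic.
\end{theorem}

In particular, the extension of $\pi$ by a subgroup of $\Mod(S)$ embeds in a hyperbolic group if and only if that subgroup lies in a convex cocompact one. None of these results decides the simple loop conjecture itself.

Our model is Thurston's theory of pleated surfaces \cite{Thurston}, together with Canary's interpolation between simplicial hyperbolic surfaces \cite{Canary} and Minsky's projection to short curves \cite{Minsky_bounded}. Coarse versions of pleated surfaces appear in work of Bowditch \cite{Bowditch}. Finiteness of the set of incompressible surfaces of given genus, up to conjugacy and mapping classes, goes back to Thurston and Gromov; see Ol'shanskii \cite{Olshanskii} and Delzant \cite{Delzant}. But finiteness does not tell us whether a given map is on the list. For that we need {\em connected} families of pleated surfaces, and $G$ is not known to act geometrically on any CAT($-1$) space. We obtain such families by comparing the Ptolemy inequality in a strongly hyperbolic metric with Penner's Ptolemy equation. For a related construction in $\PSL(2,\C)$ see Gupta--Su \cite{Gupta_Su}.

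We now fix some conventions. By Mineyev and Nica--\v{S}pakula (see \cite{Nica_Spakula}, \S4 and Thm.~6.1) there is a left-invariant, roughly geodesic hyperbolic metric $d$ on $G$, quasi-isometric to the word metric, for which $\lambda:=e^{d/2}$ satisfies
\begin{equation}\label{ptolemy}
\lambda(x,z)\lambda(y,w)\le\lambda(x,y)\lambda(z,w)+\lambda(y,z)\lambda(w,x).
\end{equation}
We measure $\tau$ using $d$, and write $[p,q]$ for a rough geodesic. The letter $C$ denotes constants depending only on $G$ and its two metrics, which may change from line to line. If $a\in G$ has infinite order, $\Ax(a)$ is the union of the word geodesics joining its fixed points at infinity. We use the following standard facts; see e.g.\/ \cite{CDP}.
\begin{enumerate}
\item[(a)] There is $\epsilon\in(0,1/2)$ with $\tau(a)>\epsilon$ for all $a$ of infinite order.
\item[(b)] Every $a$ moves some point a distance at most $\tau(a)+C$.
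\item[(c)] If $a$ has infinite order and $o\in G$, then $d(o,ao)\ge 2d(o,\Ax(a))-C$, and $\Ax(a)$ lies within $C$ of $\bigcup_n a^n[o,ao]$.
\end{enumerate}

A {\em triangulation} always has the single vertex $v$, and is taken up to isotopy rel.\/ $v$; equivalently, it is an ideal triangulation of $\Sigma:=S-v$. It has $6g-3$ edges, each of which is an essential simple loop and can be flipped. A {\em pair} $(T,o)$ consists of a triangulation and a point $o\in G$. It determines a diagram, in which the edge $e$ is labelled $o^{-1}\rho(e)o$, so we may speak of widths and moves for pairs. The group
$$E=\{(\phi,t)\in\Aut^+(\pi)\times G \; : \; \rho\circ\phi=t\rho t^{-1}\}$$
acts on pairs by $(T,o)\mapsto(\phi T,to)$, with finite stabilizers. Two pairs have isomorphic diagrams exactly when they are in the same orbit, so there are finitely many orbits of each width. The map $a\mapsto(\text{conjugation by }a,\rho(a))$ embeds $\pi$ as a normal subgroup of $E$, and $E/\pi$ surjects onto $\Gamma_\rho$.

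A {\em decorated structure} $\sigma$ is a complete finite area hyperbolic structure on $\Sigma$ together with a horocycle. This gives a horoball $B_x\subset\HH^2$ at each cusp $x$ of the universal cover. Let $\delta(x,y)$ be the signed distance from $B_x$ to $B_y$, and let $\Lambda=e^{\delta/2}$. By Penner \cite{Penner}, the values of $\Lambda$ on the edges of a triangulation may be any positive numbers, and are coordinates on the space of decorated structures. Moreover $\Lambda$ satisfies \eqref{ptolemy} with equality whenever $x,y,z,w$ are in cyclic order. The length of the horocycle is
\begin{equation}\label{horocycle}
\eta=\sum_{\text{corners}}\frac{\Lambda(e_0)}{\Lambda(e_1)\Lambda(e_2)},
\end{equation}
where $e_1,e_2$ are the sides at the corner and $e_0$ is the opposite side.

Fix $o\in G$. Each cusp $x$ determines a lift $a\tilde v$ of $v$ to the universal cover of $S$, and we put $f(x)=\rho(a)o$. The map $f$ is equivariant under $\pi_1(\Sigma)$, which acts on $G$ through $\rho$. We abbreviate $\lambda(f(x),f(y))$ to $\lambda(x,y)$. Say that $\sigma$ is {\em pleated} (for $o$) if there is a triangulation with an edge $e$, flipping to $e'$, so that $\Lambda=\lambda$ on the edges other than $e$, and $\Lambda\ge\lambda$ on both $e$ and $e'$. Let $\sigma(T,o)$ be the structure with $\Lambda=\lambda$ on every edge of $T$. It is pleated, by \eqref{ptolemy}.

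\begin{proposition}[Domination]
If $\sigma$ is pleated, then $\lambda(x,z)\le\Lambda(x,z)$ for all distinct cusps $x,z$, and $\tau(\rho(\gamma))$ is at most the length of $\gamma$ for every closed geodesic $\gamma$ of $\sigma$. Any two structures $\sigma(T,o)$ and $\sigma(T',o)$ are joined by a path of pleated structures.
\end{proposition}
\begin{proof}
Call the lifts of the edges other than $e$ {\em leaves}. We induct on the number of leaves crossed by the geodesic $xz$. If there are none, then $xz$ is a leaf or a lift of $e$ or $e'$, and there is nothing to prove. Otherwise $xz$ crosses a leaf $yw$. A leaf which crosses a side of the quadrilateral $xyzw$ cannot cross $yw$, so it crosses $xz$. Hence each side crosses fewer leaves than $xz$, and by \eqref{ptolemy} and induction
$$\lambda(x,z)\lambda(y,w)\le\Lambda(x,y)\Lambda(z,w)+\Lambda(y,z)\Lambda(w,x)=\Lambda(x,z)\Lambda(y,w).$$
Since $\lambda(y,w)=\Lambda(y,w)$, the first claim follows. For the second, divide the inequality $d(f(x),\rho(\gamma)^nf(x))\le\delta(x,\gamma^nx)$ by $n$ and let $n\to\infty$.

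Any two triangulations are related by flips, so for the last claim we may suppose $T'$ is obtained by flipping $e$ to $e'$. Keep $\Lambda=\lambda$ on the other edges. This fixes the product $X=\Lambda(e)\Lambda(e')$, and $X\ge\lambda(e)\lambda(e')$. Now increase $\Lambda(e)$ from $\lambda(e)$ to $X/\lambda(e')$.
\end{proof}

Pleated structures come with maps to $G$.

\begin{proposition}[Pleating]
If $\sigma$ is pleated, there is a map $F:\HH^2\to G$ with
$$d(F(z),F(z'))\le C(\dist(z,z')+1),\qquad d(F(\gamma z),\rho(\gamma)F(z))\le C$$
for all $z,z'\in\HH^2$ and $\gamma\in\pi_1(\Sigma)$. If $\sigma=\sigma(T,o)$ and $z,z'$ lie on one lift of an edge of $T$, then $[F(z),F(z')]$ lies within $C$ of $F([z,z'])$.
\end{proposition}
\begin{proof}
Let $r_w(z)\ge 0$ be the distance from $z$ to $B_w$. By Domination, $d(f(x),f(w))\le r_x(z)+r_w(z)$ for all cusps $x,w$ and all $z$. Say that $p\in G$ is a {\em $k$-shadow} of $z$ if $d(p,f(w))\le r_w(z)+k$ for every $w$.

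Let $xy$ be a geodesic with $\Lambda(x,y)=\lambda(x,y)$, and let $z$ lie on it. If $z$ is in $B_x$ or $B_y$, put $m(z)=f(x)$ or $f(y)$ respectively. Otherwise $r_x(z)+r_y(z)=d(f(x),f(y))$, and we let $m(z)$ be the point of $[f(x),f(y)]$ with parameter $r_x(z)$. In this case hyperbolicity gives, for every $p\in G$,
$$d(p,m(z))\le\max\big(d(p,f(x))-r_x(z),\;d(p,f(y))-r_y(z)\big)+C.$$
Taking $p=f(w)$ shows that $m(z)$ is a $C$-shadow of $z$. The same inequality shows that every $k$-shadow of $z$ is within $k+C$ of $m(z)$. Both statements are immediate when $z$ is in $B_x$ or $B_y$.

Every point of $\HH^2$ is within $2$ of a leaf, and a $k$-shadow of $z$ is a $(k+\dist(z,z'))$-shadow of $z'$. So every $z$ has a $C$-shadow $F(z)$, and all $k$-shadows of $z$ lie within $k+C$ of $F(z)$. This gives both inequalities, since the shadow relation is equivariant. The last claim holds because $F$ is within $C$ of $m$ along the edge.
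\end{proof}

Let $U\subset\Sigma$ be the cusp neighborhood bounded by the horocycle of length $1$. The geodesic representative of a simple arc $e$ meets $U$ only in its two ends. Let $|e|$ be its length outside $U$, so that $|e|=\delta(e)+2\log\eta$. A triangulation is {\em $R$-short} in $\sigma$ if $|e|\le R$ for all of its edges. In $\sigma(T,o)$ each term of \eqref{horocycle} is at most $1$, by the triangle inequality in $G$. Hence
\begin{equation}\label{edge}
|e|\le d(o,\rho(e)o)+2\log(12g)\quad\text{in }\sigma(T,o),\text{ for each edge $e$ of $T$.}
\end{equation}
Call $\sigma$ {\em thick} if it has no closed geodesic shorter than $\epsilon$. If a pleated structure is not thick, then its shortest closed geodesic is simple, is essential in $S$, and has image of finite order.

\begin{proposition}[Short triangulations]
Let $\sigma$ be pleated.
\begin{enumerate}
\item[(i)] There is a point $p\in G$, the image under $F$ of a point above $\partial U$, so that $(T,p)$ has width at most $C(R+1)$ whenever $T$ is $R$-short in $\sigma$.
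\item[(ii)] If $\sigma$ is thick, then $\Sigma-U$ has diameter at most $Cg$, and some triangulation is $Cg$-short.
\item[(iii)] If $\sigma$ is thick, then simple arcs $e,e'$ cross at most $C(|e|+1)(|e'|+1)$ times.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $z$ above $\partial U$, on the horocycle around a cusp corresponding to $\tilde v$. Each edge of an $R$-short triangulation is represented in $\pi$ by some $\gamma\in\pi_1(\Sigma)$ with $\dist(z,\gamma z)\le R+2$. So $p=F(z)$ satisfies (i).

If $\sigma$ is thick, the injectivity radius is at least $\epsilon/2$ outside $U$, and the diameter bound follows from Gauss--Bonnet. The arcs dual to the cut locus of $U$ divide $\Sigma$ into ideal polygons. The lifts of $U$ at the vertices of such a polygon are all within $Cg$ of a single point, so any triangulation of the polygons is $Cg$-short. For (iii), note that all crossings occur outside $U$, where two segments of length $\epsilon/4$ cross at most once.
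\end{proof}

The paths in the Domination Proposition keep the point $o$ fixed. However, a loop of finite order need not have a short label unless $o$ is chosen to suit it. So we need to be able to start from any $o$.

\begin{proposition}[Basepoint]
Suppose $(T,o_0)$ has width at most $L$, and no label has finite order. Then every $\rho(\pi)$-orbit in $G$ contains a point $o$ so that $T$ is $C(L+g)$-short in $\sigma(T,o)$.
\end{proposition}
\begin{proof}
Choose $o$ in the orbit to minimize $D=d(o,o_0)$. Then $o$ is at distance $D$ from the set $\rho(\pi)o_0$. Let $e$ be an edge, and $a=\rho(e)$. By (c), $\Ax(a)$ lies within $CL$ of $\langle a\rangle o_0$, so $d(o,\Ax(a))\ge D-CL$. By (c) again and the triangle inequality,
$$2D-CL\le d(o,ao)\le 2D+CL.$$
Now \eqref{horocycle} gives $\eta\le 12g\exp(-D+CL)$, and so $|e|\le CL+2\log(12g)$.
\end{proof}

\begin{proposition}[Joining]
Suppose $(T,o)$ and $(T',o')$ have width at most $W$, and each edge of $T'$ crosses $T$ at most $I$ times. Then they are joined by moves through pairs of width at most $(I+1)W+C$.
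\end{proposition}
\begin{proof}
By Disarlo--Parlier \cite{Disarlo_Parlier}, \S2.2, one can flip from $T'$ to $T$ without increasing the greatest number of times that an edge crosses $T$. An arc which crosses $T$ at most $I$ times is a product of at most $I+1$ edges of $T$. So we can get from $(T,o)$ to $(T',o)$ within width $(I+1)W$. Now move $o$ to $o'$ along a word geodesic. Along it, the displacement of any element in the word metric is at most $C$ more than the larger of its values at the ends.
\end{proof}

We can now put these together.

\begin{proposition}[Connectivity]
Let $(T_0,o_0)$ have width at most $L$, let $N=C_G(L+g)^4$ for a sufficiently large constant $C_G$, and let $\mathcal R$ be the set of pairs that can be reached from $(T_0,o_0)$ within width $N$. Suppose no member of $\mathcal R$ is $N$-compressible. Then $\rho$ is incompressible, and every pair of width at most $L$ has a $\pi$-translate in $\mathcal R$.
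\end{proposition}
\begin{proof}
Put $R=C_1(L+g)$ and $W=C_2R$, where $C_1$, then $C_2$, and then $C_G$ are chosen large compared to the constants above. Say that a pair is {\em adapted} to a pleated structure $\sigma$ if its triangulation is $R$-short in $\sigma$ and its width is at most $W$. Say that $\sigma$ is {\em reached} if some member of $\mathcal R$ is adapted to it.

A reached structure is thick. Otherwise it has a simple closed geodesic shorter than $\epsilon$, whose image has finite order. This geodesic has a collar of width $1$ disjoint from $U$, so it meets an $R$-short triangulation in at most $6gR\le N$ points, contrary to hypothesis.

It follows that if $\sigma$ is reached, then {\em every} pair adapted to $\sigma$ is in $\mathcal R$. Indeed, by (iii) the Joining Proposition applies to any two adapted pairs with $I=CgR^2$, and $(I+1)W+C\le N$.

By (i) and (ii), every thick pleated structure has an adapted pair whose triangulation is $(R-1)$-short. This pair is also adapted to all nearby pleated structures. Since thickness is a closed condition, the reached structures along any path of pleated structures form a set which is both open and closed.

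No edge of $T_0$ has finite order, since an edge can be pushed off the vertex to meet the $1$-skeleton in at most $12g$ points. So by the Basepoint Proposition every $\rho(\pi)$-orbit contains a point $o$ for which $(T_0,o_0)$ is adapted to $\sigma(T_0,o)$. By Domination and the last paragraph, $\sigma(T,o)$ is then reached for all $T$. We conclude that {\em every pair has a $\pi$-translate $(T,o)$ for which $\sigma(T,o)$ is reached}.

If the pair has width at most $L$, then $(T,o)$ is adapted to $\sigma(T,o)$ by \eqref{edge}, and therefore lies in $\mathcal R$.

Finally, suppose some essential simple loop has image of finite order. Make it an edge $e$ of a triangulation $T$, and use (b) to choose $o$ with $d(o,\rho(e)o)\le C$. After translating by $\pi$ we may assume $\sigma(T,o)$ is reached. In this structure $|e|\le R$, by \eqref{edge}. So by (iii), $e$ crosses the triangulation of an adapted pair at most $CgR^2$ times. Pushing $e$ off the vertex, we see that this member of $\mathcal R$ is $N$-compressible, a contradiction.
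\end{proof}

\begin{proof}[Proof of Theorem~\ref{certificate}]
Moves preserve compressibility, so the criterion follows from the Connectivity Proposition. To test it, guess the moves one at a time, storing only the current diagram. Each new label is guessed as a word of length at most $N$, and checked by Dehn's algorithm. At the end guess a normal curve of weight at most $N$, and check that it is connected, is not the link of the vertex, and has image of finite order. The last check is again a word problem, since torsion in $G$ has bounded order. This all takes polynomial space, and Savitch's theorem makes it deterministic. Hardness is proved in Example~\ref{hard} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lengths}]
Fix $(T_0,o_0)$ and $N$ as in the Connectivity Proposition. Form the graph whose vertices are the $\pi$-orbits of pairs of width at most $N$, and whose edges are moves. It is locally finite, and $E/\pi$ acts with finite stabilizers and finitely many orbits. The orbit of $(T_0,o_0)$ lies in a single component. So $E/\pi$ is finitely generated, and so is its quotient $\Gamma_\rho$.

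We now let $K$ denote constants which may depend on $\rho$ and $\ell$. The upper bound holds because $\tau\circ\rho\le K\ell$, and $\tau\circ\rho$ is $\Gamma_\rho$-invariant. For the lower bound, make $\gamma$ an edge $e$ of a triangulation $T$, and choose $o$ by (b). Put $\tau_0=\tau(\rho(\gamma))>\epsilon$. The structure $\sigma(T,o)$ is thick because $\rho$ is incompressible, and $|e|\le K\tau_0$ by \eqref{edge}. Let $(T',p)$ be a pair of width at most $Cg$ with $T'$ a $Cg$-short triangulation. By (iii), $e$ is a product of at most $K\tau_0$ edges of $T'$. Some element of $E$ takes $(T',p)$ into a fixed finite set of pairs, and its image $\phi\in\Gamma_\rho$ satisfies $\ell(\phi\gamma)\le K\tau_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normalizers}]
Let $H=\rho(\pi)$. Since $\rho$ is injective, $(\phi,t)\mapsto t$ identifies $E$ with a subgroup of index at most $2$ in the normalizer of $H$. We have just seen that $Q:=E/H$ is finitely generated.

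We claim there is a constant $K_0$ so that for every triangulation $T$, some coset $tH\in Q$ contains the axes of all the edges of $T$ in its $K_0$-neighborhood. To see this, let $F$ and $p$ be as above for the thick structure $\sigma(T,1)$. The point $p$ belongs to a pair of width at most $Cg$, and there are finitely many $E$-orbits of these, so $p$ is within $K$ of some $t\in E$. By the diameter bound, $F$ maps the whole preimage of $\Sigma-U$ within $K$ of $Ht=tH$. Now let $e$ be an edge of $T$ and $a=\rho(e)$. The part of $e$ outside $U$ lifts to a segment $[z,z']$ with $F(z')$ within $C$ of $aF(z)$. By the Pleating Proposition, $[F(z),aF(z)]$ lies within $K$ of $Ht$. Since $a$ preserves $Ht$, the claim follows from (c).

For an essential simple loop $\gamma$, let $\Pi(\gamma)\subset Q$ be the set of cosets whose $K_0$-neighborhood contains $\Ax(\rho(\gamma))$. This depends only on the free homotopy class of $\gamma$, and $\Pi$ is $Q$-equivariant. If $tH$ and $t'H$ are both in $\Pi(\gamma)$, then $t^{-1}t'H$ contains an element within $2K_0$ of the identity. So the sets $\Pi(\gamma)$ have uniformly bounded diameter in $Q$. Two disjoint simple loops are homotopic to edges of a common triangulation, so by the claim their sets intersect.

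Thus $\Pi$ is an equivariant, coarsely Lipschitz map from the curve graph of $S$ to $Q$, and therefore an orbit map from $Q$ to the curve graph is a quasi-isometric embedding. Hence $Q\to\Gamma_\rho$ has finite kernel, and $\Gamma_\rho$ is convex cocompact by Kent--Leininger \cite{Kent_Leininger} and Hamenst\"adt \cite{Hamenstadt}. The preimage in $\Aut^+(\pi)$ of a convex cocompact group is hyperbolic \cite{Hamenstadt,Mj_Sardar}, and $E$ maps onto this preimage with finite kernel.
\end{proof}

It remains to exhibit a group for which the problem is hard. The idea is to let the monodromy of a fibered $3$-manifold carry out a computation on the finite covers of the fiber. Using mapping classes as reversible circuits is due to Kuperberg--Samperton \cite{Kuperberg_Samperton}.

\begin{example}\label{hard}
{\em A hard problem.} Fix $j\ge1$. A {\em machine} consists of $m$ wires carrying initial bits, a family of disjoint Toffoli gates, a permutation $u$ of the wires, and a set $J$ of $j$ wires. A Toffoli gate adds the product of two control wires to a target wire, mod $2$. One step of the machine applies the gates and then $u$. We require that the wires in $J$ start at $0$ and always carry equal bits, and we say the machine {\em rings} if they ever carry $1$.

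It is PSPACE-hard to decide whether a machine rings. Indeed, take a deterministic polynomial space computation with a unique accepting configuration, which has no successor. Its component in the undirected graph of configurations is a tree. Order the edges at each vertex cyclically, and permute the directed edges by sending an edge arriving at a vertex to the next edge leaving it. The orbit of an edge at the initial configuration visits the accepting one if and only if the computation accepts; this is the argument of \cite{LMT}. Add $j$ bits which are toggled at each such visit. The resulting permutation and its inverse are computable in polynomial time. By Bennett's method \cite{Bennett} the permutation is therefore computed by a sequence of polynomially many Toffoli gates, using auxiliary constant wires which are restored at the end. Take one copy of the wires for each gate, let the $k$th gate act on the $k$th copy, and let $u$ shift the copies cyclically. Put the data and $J$ in the first copy, and zeros elsewhere.

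\smallskip
{\em An automorphism.} Let $A_5^m\rtimes\Sym(m)$ act on $n=5m$ points, and encode a vector of bits $(b_i)$ by $(\iota^{b_i})\in A_5^m$, where $\iota=(12)(34)$. Every function $A_5^3\to A_5$ is given by a word in the variables and constants \cite{Maurer_Rhodes}. So there is a fixed word $\mu(\cdot,\cdot,\cdot)$, involving two generators $a_1,a_2$ of the diagonal $A_5$, which computes the bitwise product of three vectors. Let $\Phi$ be the free group on the sixteen letters
$$x,\;y,\;d_1,\;d_2,\;a_1,\;a_2,\;s_1,\;s_2,\;u,\;c,\;c_J,\;z_1,\;z_2,\;z_3,\;z_4,\;w.$$
Put $\nu=\mu(c,s_1xs_1^{-1},s_2xs_2^{-1})$, $q=\mu(c_J,x,x)$ and $q_i=z_iqz_i^{-1}$. Each of the substitutions
$$y\leftarrow y\nu,\quad x\leftarrow xy,\quad y\leftarrow y\nu,\quad x\leftarrow uxu^{-1},\quad d_1\leftarrow d_1q_1q_2,\quad d_2\leftarrow d_2q_3q_4$$
is invertible. So there is an automorphism $\psi$ of $\Phi$ such that replacing a homomorphism $h$ by $h\psi$ performs them, in this order, on the values of the letters.

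A machine determines $h:\Phi\to\Sym(n)$ as follows. The letter $x$ goes to the initial bits, and $y,d_1,d_2$ go to the identity. The letters $c$ and $c_J$ mark the targets and the set $J$. Conjugation by $s_i$ moves the $i$th control of each gate to its target, $u,a_1,a_2$ have their given meanings, and $w$ goes to an $n$-cycle. The first four substitutions then perform one step of the machine, and restore $y$ to the identity.

If the machine never rings, then $h\psi^k(d_1)=h\psi^k(d_2)=1$ for all $k\ge0$, and by periodicity for all $k\in\Z$. If it first rings at step $k$, then each $h\psi^k(d_i)$ is a product of two conjugates of a known involution with $2j$ transpositions. Now every permutation of a set $\Omega$ of $j$ points is a product of two involutions. Since $n\ge5j$, each of these can be padded outside $\Omega$ to have exactly $2j$ transpositions. So we may choose the $h(z_i)$ so that $h\psi^k(d_1)$ and $h\psi^k(d_2)$ preserve $\Omega$ and act on it in any prescribed way. Note that $\psi$ does not depend on $j$ or on this action, which we choose later.

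\smallskip
{\em The group.} Let $Y$ be the boundary of a handlebody with fundamental group $\Phi$, with a hyperbolic metric, and let $\theta:\pi_1(Y)\to\Phi$ be the quotient map. Let $P\subset Y$ be a pair of pants with geodesic boundary whose fundamental group maps isomorphically to $\langle d_1,d_2\rangle$. Realize $\psi$ by an orientation-preserving homeomorphism $\phi$ of the handlebody, so that $\theta\phi=\psi\theta$. Twists about meridians act trivially on $\Phi$ and generate a group containing independent pseudo-Anosov maps. After composing with an element of this group we may therefore assume $\phi$ is pseudo-Anosov on $Y$. Then $M=\pi_1(Y)\rtimes_\phi\langle t\rangle$ is torsion-free and hyperbolic, by Thurston. By Kapovich \cite{Kapovich}, every noncyclic subgroup of $M$ contains a free group of rank $2$ which is malnormal and quasiconvex in $M$. Choose such a group $A$ in the commutator subgroup of $\pi_1(P)$.

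Fix a large constant $r$. Say that $\gamma\in M$ {\em follows} a coset of $A$ for distance $D$ if $\Ax(\gamma)$ passes within $r$ of two points of the coset which are at least $D$ apart. We claim that the following holds when $D$ is large.

\smallskip
$(*)$ {\em If $b,\gamma\in\pi_1(Y)$, and $\gamma\ne1$ follows $bA$ for distance $D$, then the axis of $\gamma$ in $\widetilde Y=\HH^2$ crosses its translate by some element of $b\pi_1(P)b^{-1}$.}
\smallskip

We may take $b=1$. By Mitra \cite{Mitra}, a geodesic in $M$ from $\gamma^{-i}$ to $\gamma^i$ stays uniformly close to the union over $k\in\Z$ of the geodesics in the fibers $\pi_1(Y)t^k$ from $\gamma^{-i}t^k$ to $\gamma^it^k$. Only boundedly many fibers come near $A$, and for these the geodesic is uniformly close to the one with $k=0$. Letting $i\to\infty$, we see that the axis of $\gamma$ in $\HH^2$ passes uniformly close to two distant points of an orbit of $A$. If $(*)$ failed for arbitrarily large $D$, we could translate these axes by $A$ and take a limit. This would give a geodesic with both endpoints in the limit set of $A$, and crossing none of its $\pi_1(P)$-translates. But a complete simple geodesic in $P$ is asymptotic to $\partial P$. So the limit set of the finitely generated group $A$ would contain a fixed point of a peripheral element of $\pi_1(P)$, and $A$ would contain a power of this element. That is impossible, since peripheral elements are homologically essential in $P$. This proves $(*)$.

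Now let $\alpha\in A$ be a long $C'(1/6)$ word which is not a proper power, and put $G=M/\langle\!\langle\alpha\rangle\!\rangle$. This is a long Dehn filling of the relatively hyperbolic pair $(M,A)$, so $G$ is hyperbolic \cite{Osin} and torsion-free (\cite{Groves_Manning}, \S4). Moreover, if $\alpha$ is long enough, then every nontrivial element of the kernel of $M\to G$ follows some coset of $A$ for distance $D$. For an element which does not has an axis in the cusped space of $(M,A)$ whose depth is bounded in terms of $D$. For long fillings the quotient of the cusped space is uniformly hyperbolic, and the quotient map is isometric on large balls centered at bounded depth (see \cite{AGM}, \S2). So this axis maps to a local geodesic, and the element has infinite order in $G$.

By Scott \cite{Scott} there is a finite cover of $P$ in which $\alpha$ lifts to a simple loop. Let $j$ be its degree, and let the prescribed action on $\Omega$ be its monodromy.

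\smallskip
{\em The reduction.} Given a machine, let $S_k\to Y$ be the $n$-sheeted cover with monodromy $h\psi^k\theta=h\theta\phi^k$. It is connected because $h(w)$ is an $n$-cycle. Put $S=S_0$, and let $\rho$ be the composition $\pi_1(S)\subset M\to G$. A diagram for $\rho$ can be written down in polynomial time: lift a triangulation of $Y$, collapse a spanning tree, delete edges to get a single polygon, and add diagonals. Conjugation by $t^{-k}$ takes $\pi_1(S)$ to $\pi_1(S_k)$ and is induced by a homeomorphism, so it preserves simple loops.

If the machine first rings at step $k$, then $\alpha$ lifts to a simple loop in $S_k$, and $\rho$ is compressible. Conversely, suppose $\rho$ kills an essential simple loop $\gamma$. Then $\gamma$ follows some coset $t^kbA$ for distance $D$, with $b\in\pi_1(Y)$. So $t^{-k}\gamma t^k$, which is simple in $S_k$, follows $bA$. If the machine never rings then $b\pi_1(P)b^{-1}\subset\pi_1(S_k)$, and this contradicts $(*)$. Hence $\rho$ is compressible if and only if the machine rings. This completes the proof of Theorem~\ref{certificate}.
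\end{example}

\end{document}
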